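\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\Real}{\mathbb R}
\newcommand{\Ztwo}{\mathbb Z/2}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Bijective mappings of tetrahedral meshes]{Bijective Mappings Of Tetrahedral Meshes \\ And A Polynomial Schoenflies Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that a bijective map between two tetrahedral meshes of ball topology can always be computed in polynomial time, if the meshes may be refined.

The first result takes two such meshes in $\Real^3$, with $n$ tetrahedra each, and a bijection between their boundaries. It produces refinements with $n^{O(1)}$ tetrahedra and a bijective simplicial map between them that extends the boundary map. No shellability or convexity is assumed. This is a three-dimensional counterpart of the compatible triangulation theorem of Aronov, Seidel and Souvaine.

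The second result is a polynomial form of the piecewise-linear Schoenflies theorem. Every polyhedral sphere with $n$ triangles in $\Real^3$ is carried to the boundary of a tetrahedron by a homeomorphism of space with $n^{O(1)}$ linear pieces.

The third result shows that the topological assumption is needed. For meshes of genus three, exponential refinement can be unavoidable.

The main tool is a nesting argument that combines many piecewise-linear maps so that their sizes add.
\end{abstract}

\maketitle

\section{Introduction}

Transferring data between two solid shapes, or morphing one into the other, starts from a bijection between two volumes. When the volumes are tetrahedral meshes, one asks for a simplicial map with prescribed boundary values. Lipman \cite{Lipman} showed how to recognize a solution: a simplicial map that keeps every element positively oriented and maps the boundary bijectively onto the target's boundary is a bijection. This criterion does not say how to find a solution, and a given mesh may have none. The mesh must then be refined, and the question is by how much.

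In the plane the answer is known. Aronov, Seidel and Souvaine \cite{ASS} proved that two simple $n$-gons with a given vertex correspondence have isomorphic triangulations with $O(n^2)$ triangles, and that this is optimal. The goal of this paper is a polynomial bound in space.

That some refinement suffices follows from Alexander's theorem that a polyhedral sphere in $\Real^3$ bounds a piecewise-linear ball \cite{Alexander}. His proof slices the sphere by planes and simplifies it step by step. When piecewise-linear maps are composed, however, their numbers of pieces multiply, so the direct estimate is exponential. For closely related problems exponential growth is unavoidable. Hass, Snoeyink and Thurston \cite{HST} found unknotted polygons all of whose spanning discs have exponentially many triangles. King \cite{King} used them to build abstract triangulated $3$-spheres that are exponentially far from being polytopal.

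Our first result is that this growth does not occur for balls in $\Real^3$. Any boundary bijection between two meshes of ball topology extends to a simplicial bijection after polynomial refinement, and the extension is computed in polynomial time in exact arithmetic. It follows that every such mesh has a shellable refinement of polynomial size.

Our second result gives the same bound for a homeomorphism of all of space that straightens a polyhedral sphere.

Our third result shows that the first one fails for meshes of genus three.

Earlier methods with a bijectivity guarantee in three dimensions are of two kinds. Alexa \cite{Alexa} extends Tutte's theorem \cite{Tutte,Floater} to a restricted class of tetrahedral meshes, without refinement. The other methods refine. Simplicial foliations \cite{CSZ} and progressive expansion \cite{NCB23,NCB24} have guarantees for shellable meshes, and they have been developed to handle prescribed boundary maps, star-shaped targets \cite{HC} and general targets of ball topology \cite{HBC}. We know of no polynomial bound on their output for all inputs. Shellability is NP-hard to decide for triangulated balls \cite{PT}. Every triangulated ball has some shellable refinement \cite{BM}, and one barycentric subdivision is enough when the ball is a convex body in $\Real^3$ \cite{AB}.

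The closest work in topology is that of King \cite{King} and Mijatovi\'c \cite{Mij}, who simplify any triangulated $3$-sphere by $2^{O(n^2)}$ local moves. King also shows that the number of moves is polynomial when the triangulation has a simple sweep by spheres. His moves are inverse edge contractions, which need not be refinements, so this does not give a map with polynomially many pieces. We use several classical ideas: slicing and capping from \cite{Alexander}, the Alexander cone trick, the construction of a collar by local pushes \cite{Connelly}, and the convex hull lift of \cite{GP}. Our lower bound adapts the braids of \cite{HST}. The new point is to organize the construction so that every long chain of compositions consists of affine maps.

\section{Preliminaries and Main Results}

A \emph{mesh} is a finite connected three-dimensional simplicial complex in which the link of each vertex is a $2$-sphere or a disc. It is a mesh \emph{in} $\Real^3$ if its simplices are straight simplices of $\Real^3$ that meet face to face. Points of an abstract complex are described by barycentric coordinates. We do not distinguish between a complex and its underlying space. A \emph{refinement} subdivides each simplex into straight simplices. Standard facts of piecewise-linear (PL) topology are in \cite{RS}.

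A PL map $f:X\to Y$ between complexes is given by a list of \emph{pieces}, together with the images of their vertices. The pieces are simplices that cover $X$. Each lies in a simplex of $X$ and is mapped affinely into a simplex of $Y$. Pieces may overlap and need not meet face to face. All coordinates are rational, and running time is measured in bit operations.

\begin{theorem}\label{thm:map}
There is an absolute constant $c$ with the following property. Let $M$ and $N$ be meshes in $\Real^3$, each homeomorphic to a ball and with at most $n$ tetrahedra. Let $\varphi:\partial M\to\partial N$ be a PL homeomorphism with at most $n$ pieces. Then $M$ and $N$ have refinements with $O(n^c)$ tetrahedra and a simplicial isomorphism $\Phi$ between these refinements that extends $\varphi$. They can be computed in polynomial time.
\end{theorem}

The output can be checked independently by the criterion of \cite{Lipman}. Since $\varphi$ is arbitrary, the theorem also applies to meshes of any topology that have been cut into corresponding balls, once the map is chosen on the cuts.

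A triangulation of a convex polytope is \emph{regular} if its simplices are the domains of linearity of a convex function.

\begin{corollary}\label{cor:shell}
Every mesh in $\Real^3$ that is homeomorphic to a ball has a refinement of polynomial size, computable in polynomial time, that is isomorphic to a regular triangulation of a tetrahedron. In particular this refinement is shellable.
\end{corollary}

The next result controls both sides of a sphere.

\begin{theorem}\label{thm:schoenflies}
Let $\Sigma$ be a polyhedral $2$-sphere with $n$ triangles in the interior of a tetrahedron $T\subset\Real^3$. One can compute in polynomial time a PL homeomorphism of $T$ with $n^{O(1)}$ pieces that fixes $\partial T$ pointwise and maps $\Sigma$ onto the boundary of a tetrahedron. It is joined to the identity by a PL isotopy, fixed on $\partial T$, with $n^{O(1)}$ pieces.
\end{theorem}

The assumption on the topology in Theorem~\ref{thm:map} cannot be dropped.

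\begin{theorem}\label{thm:lower}
There is $\lambda>1$ such that for every $k$ there are meshes $M_k,N_k$ in $\Real^3$ with $O(k)$ tetrahedra, both handlebodies of genus three, and a PL homeomorphism $\partial M_k\to\partial N_k$ with $O(k)$ pieces, with the following property. The boundary map extends to a PL homeomorphism $M_k\to N_k$, but every such extension has $\Omega(\lambda^k)$ pieces.
\end{theorem}

Theorems~\ref{thm:map} and~\ref{thm:schoenflies} follow from one statement about abstract meshes, which needs a few definitions.

A construction is \emph{efficient} if it has two properties. It runs in polynomial time, and the number of simplices and pieces in its output is bounded by a polynomial in the number of simplices and pieces in its input.

Fix a $4$-simplex $\Delta^4$, a facet $\Delta=\Delta^3$ of it, and a facet $\Delta^2$ of $\Delta$. We view $\Delta$ as a tetrahedron in $\Real^3$. For $d=2,3$, a \emph{chart} of a triangulated $d$-ball is a PL homeomorphism onto $\Delta^d$. A chart of a triangulated $d$-sphere is a PL homeomorphism onto $\partial\Delta^{d+1}$.

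Let $M$ be a mesh whose boundary components are $2$-spheres $F_0,\dots,F_k$, with charts $\rho_0,\dots,\rho_k$. A \emph{standard embedding} of $M$ consists of a PL embedding $\Phi:M\to\Delta$ and injective affine maps $\alpha_1,\dots,\alpha_k:\Delta\to\inter\Delta$ with disjoint images, such that
\[
\Phi(M)=\Delta\setminus\bigcup_{j\ge1}\inter\alpha_j(\Delta),\qquad \Phi|_{F_0}=\rho_0,\qquad \Phi|_{F_j}=\alpha_j\rho_j\quad(j\geq1).
\]
For $k=0$ this is a chart of $M$ with prescribed boundary values.

Finally, order the vertices of $M$ as $v_1,\dots,v_m$, and let $h$ be the function that is affine on each simplex and has $h(v_i)=i$. A \emph{slice} is a component of $h^{-1}(t)$ for a non-integer $t$. It is a compact surface. The order is \emph{planar} if every slice is homeomorphic to a subset of the $2$-sphere.

\begin{theorem}\label{thm:sweep}
Let $M$ be a mesh with $H_1(M;\Ztwo)=0$ whose boundary is a non-empty union of $2$-spheres. Given a planar order of its vertices and charts of its boundary components, a standard embedding of $M$ can be constructed efficiently.
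\end{theorem}

To prove this we fill each boundary sphere with an abstract ball, chosen so that the slices close up to spheres. These spheres cut the filled mesh into simple parts, arranged in a tree. Each part is mapped, independently of the others, onto a tetrahedron with tetrahedral holes. It is then placed in a hole of its parent by an affine map.

\section{Charts and the Nesting Argument}

We begin with the basic operations on PL maps. Inverting a homeomorphism does not change its number of pieces, and gluing maps that agree on their common domain adds the numbers. Suppose $f$ has $s$ pieces $\sigma$ and $g$ has $s'$ pieces $\sigma'$. The sets $\sigma\cap f^{-1}(\sigma')$ are convex polytopes of bounded complexity, and triangulating them presents $gf$ with $O(ss')$ pieces. Restricting a map to a subcomplex, coning it, multiplying it by an interval, and passing between two triangulations of the same polyhedron are efficient for the same reason.

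A bounded number of rounds of efficient constructions, each round consisting of polynomially many independent applications, is again efficient. We use this without further comment. Only Lemma~\ref{lem:nest} involves an unbounded number of rounds. A ball or sphere is called \emph{charted} if a chart is given or has been constructed.

\begin{lemma}\label{lem:basic}
The following constructions are efficient, where $d\in\{2,3\}$.
\begin{enumerate}
\item Charting a triangulated disc.
\item Extending a PL homeomorphism between the boundaries of two charted $d$-balls to a PL homeomorphism of the balls.
\item Charting the union of two charted $d$-balls that meet exactly in their common boundary. In particular, charting a triangulated $2$-sphere.
\item Charting the cone over a triangulated disc or $2$-sphere, and the product of a triangulated disc with an interval.
\item Extending an orientation preserving PL homeomorphism between the boundaries of two oriented triangulated annuli to a PL homeomorphism of the annuli.
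\end{enumerate}
\end{lemma}

\begin{proof}
(1) Place the boundary vertices, in order, at the vertices of a strictly convex polygon, and each interior vertex at the average of its neighbours. This is a rational linear system. By Tutte's theorem, in the form given by Floater \cite{Floater}, the resulting simplicial map is a homeomorphism onto the polygon. Map the boundary of the polygon onto $\partial\Delta^2$, and cone from interior points.

(2) The charts turn the given map into a homeomorphism of $\partial\Delta^d$. Cone it from the barycenter.

(3) Map the first ball onto a facet of $\Delta^{d+1}$. The other facets form a ball with a fixed chart, so (2) extends the map over the second ball. A $2$-sphere is the union of a triangle and a disc.

(4) Cone the chart given by (1) or (3), or multiply it by an interval. The prism $\Delta^2\times[0,1]$ has a fixed chart.

(5) After refining, join the two boundary circles of the first annulus by a simple edge path through its interior. Join the images of the endpoints by such a path in the second annulus, and map one path onto the other. Cut both annuli open along the paths. By the orientation hypothesis we get a homeomorphism between the boundaries of two discs. Apply (1) and (2), and glue back.
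\end{proof}

The next two lemmas are proved in the appendix.

\begin{lemma}\label{lem:collar}
Let $Y$ be a mesh, and let $Y^+$ be obtained by attaching $\partial Y\times[0,1]$ along $\partial Y\times\{0\}$. A PL homeomorphism $Y^+\to Y$ that sends $(y,1)$ to $y$ for all $y\in\partial Y$ can be constructed efficiently.
\end{lemma}

\begin{lemma}\label{lem:invert}
Let $\sigma$ be a tetrahedron in the interior of a facet of $\Delta^4$. A PL homeomorphism $\iota:\partial\Delta^4\setminus\inter\sigma\to\sigma$ that fixes $\partial\sigma$ pointwise can be constructed efficiently.
\end{lemma}

We now come to the nesting argument. A \emph{tree decomposition} of a complex $Y$ is a cover by subcomplexes $Y_u$, indexed by the nodes of a tree, such that $Y_u\cap Y_w=\emptyset$ whenever $u$ and $w$ are distinct and not adjacent. Once a root is chosen, $\Gamma_w$ denotes the intersection of $Y_w$ with the part of its parent.

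\begin{lemma}\label{lem:nest}
Let $(Y_u)$ be a rooted tree decomposition of $Y$. Suppose we are given PL embeddings $\phi_u:Y_u\to\Delta$, and an injective affine map $\alpha_w:\Delta\to\Delta$ for each non-root node $w$. Assume that for every $u$, with $w$ ranging over its children:
\begin{enumerate}
\item the tetrahedra $\alpha_w(\Delta)$ are disjoint, and together with $\phi_u(Y_u)$ they cover $\Delta$;
\item $\phi_u=\alpha_w\phi_w$ on $\Gamma_w$;
\item $\phi_u(Y_u)\cap\alpha_w(\Delta)=\phi_u(\Gamma_w)$.
\end{enumerate}
Then a PL homeomorphism $Y\to\Delta$ that extends the embedding of the root can be constructed efficiently.
\end{lemma}

\begin{proof}
Let $Y_{\geq u}$ be the union of the parts of $u$ and its descendants. Working up from the leaves, define $\Phi_u:Y_{\geq u}\to\Delta$ to be $\phi_u$ on $Y_u$ and $\alpha_w\Phi_w$ on $Y_{\geq w}$, for each child $w$. Assume that each $\Phi_w$ is a homeomorphism. Since $Y_u\cap Y_{\ge w}=\Gamma_w$, the map $\Phi_u$ is well defined by (2). By (1) it is onto, and different subtrees have disjoint images. If $x\in Y_u$ and $y\in Y_{\geq w}$ have the same image, then $x\in\Gamma_w\subset Y_{\geq w}$ by (3), and so $x=y$. Hence $\Phi_u$ is a homeomorphism.

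The map obtained at the root equals $A_u\phi_u$ on $Y_u$, where $A_u$ is the product of the maps $\alpha_w$ along the path from the root to $u$. As $A_u$ is affine, the number of pieces is the sum of the numbers of pieces of the $\phi_u$. Write each $\alpha_w$ as an integer $4\times4$ matrix over a common denominator. Bit lengths then add under multiplication, up to a constant per factor, so $A_u$ has polynomial bit length.
\end{proof}

We apply this twice, first to parts glued along discs and then to parts glued along spheres.

\begin{proposition}\label{prop:discs}
Suppose $Y$ has a tree decomposition into charted $3$-balls, in which adjacent balls meet in a disc that lies in the boundary of both. Then $Y$ is a ball and can be charted efficiently.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the union of the three facets of $\Delta$ other than $\Delta^2$, and call their common vertex the apex. Let $\omega:\Delta^2\to\Lambda$ be the homeomorphism that fixes $\partial\Delta^2$, sends the barycenter to the apex, and is affine on the three triangles so formed. Root the tree and choose one chart for each gluing disc.

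Consider one ball $B$. Let $D_0$ be the disc it shares with its parent, and $D_1,\dots,D_k$ the discs it shares with its children. These discs are disjoint, because non-adjacent balls are. For the root, let $D_0$ be any small triangle in $\partial B$ that misses the other discs. Write $\rho_j:D_j\to\Delta^2$ for the charts.

Let $E=\partial B\setminus\inter D_0$. By Lemma~\ref{lem:basic}, the restriction of $\rho_0$ to $\partial D_0$ extends to a homeomorphism $g:E\to\Delta^2$. For each $j\geq1$ choose a triangle $\tau_j\subset\inter D_j$ inside a piece of $g$, and put $t_j=g(\tau_j)$. Choose an affine bijection $a_j:\Delta^2\to t_j$ such that
\[
g^{-1}a_j\rho_j:D_j\to\tau_j
\]
preserves the orientation of $\partial B$. The regular neighbourhoods $D_j^+$ of the $D_j$ in the second barycentric subdivision are disjoint discs in $\inter E$. Apply Lemma~\ref{lem:basic}(5) to the annuli $D_j^+\setminus\inter D_j$ and $D_j^+\setminus\inter\tau_j$. It extends the displayed map to a homeomorphism of $D_j^+$ that fixes $\partial D_j^+$. Together these give a homeomorphism $e$ of $E$, equal to the identity outside the $D_j^+$, with $ge=a_j\rho_j$ on $D_j$. By Lemma~\ref{lem:basic}(2) there is a homeomorphism $f:B\to\Delta$ that equals $\omega\rho_0$ on $D_0$ and $ge$ on $E$.

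Next we press a dent into $\Delta$ over each $t_j$. Let $o$ be the barycenter of $\Delta$, let $b_j$ be the barycenter of $t_j$, and let $m_j$ be the midpoint of $ob_j$. The tetrahedra $\conv(t_j,o)$ meet only in $o$. Split each into three tetrahedra around the segment $ob_j$. Define $\kappa:\Delta\to\Delta$ to be affine on these, to send $b_j$ to $m_j$, to fix their other vertices, and to be the identity elsewhere. Let $\alpha_j$ be the affine map that extends $a_j$ and sends the apex to $m_j$. The dents $\alpha_j(\Delta)$ are disjoint, and $\kappa$ is a homeomorphism onto the closure of their complement. Its image meets $\alpha_j(\Delta)$ in $\alpha_j(\Lambda)$. Moreover $\kappa$ fixes $\Lambda$, and $\kappa a_j=\alpha_j\omega$.

Thus $\phi=\kappa f$ equals $\omega\rho_0$ on $D_0$ and $\alpha_j\omega\rho_j$ on $D_j$. The maps $\phi$ of all the balls are built independently of each other, and they satisfy the hypotheses of Lemma~\ref{lem:nest}.
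\end{proof}

If $Y$ is a mesh whose boundary components are spheres, $\wh Y$ denotes the closed mesh obtained by attaching a cone to each of them.

\begin{lemma}\label{lem:holes}
Given a chart of $\wh Y$ and charts $\rho_0,\dots,\rho_k$ of the boundary spheres $F_0,\dots,F_k$ of $Y$, a standard embedding of $Y$ can be constructed efficiently.
\end{lemma}

\begin{proof}
Let $\psi$ be the chart of $\wh Y$. Coning $\rho_j^{-1}$ gives a homeomorphism $c_j$ from $\Delta$ onto the cone over $F_j$. Choose a homothety $\eta_0$ of positive ratio that maps $\Delta$ into the interior of a three-dimensional piece of $\psi c_0$. Polynomially many bits suffice for this. Then $\theta=\psi c_0\eta_0$ maps $\Delta$ affinely onto a tetrahedron $\sigma$ in the interior of a facet of $\Delta^4$. With $\iota$ from Lemma~\ref{lem:invert},
\[
\psi'=\theta^{-1}\iota\,\psi:\ \wh Y\setminus\inter c_0\eta_0(\Delta)\longrightarrow\Delta
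\]
is a homeomorphism, and $\psi'c_0\eta_0$ is the identity on $\partial\Delta$.

For $j\geq1$ choose a homothety $\eta_j$ in the same way for the map $\psi'c_j$, and put $\alpha_j=\psi'c_j\eta_j$. These maps are affine, and their images are disjoint and lie in $\inter\Delta$. The map $\psi'$ takes
\[
Y'=\wh Y\setminus\bigcup_{j\geq0}\inter c_j\eta_j(\Delta)\qquad\text{onto}\qquad\Delta\setminus\bigcup_{j\geq1}\inter\alpha_j(\Delta).
\]

The shell $\Delta\setminus\inter\eta_j(\Delta)$ is a union of four truncated pyramids. Matching their barycentric subdivisions with those of four prisms gives a homeomorphism from $\partial\Delta\times[0,1]$ onto the shell, with $(x,0)\mapsto x$ and $(x,1)\mapsto\eta_j(x)$. Together with $\rho_j$ and $c_j$, this identifies $Y^+$ with $Y'$. Lemma~\ref{lem:collar} now gives a homeomorphism $Y\to Y'$ that equals $c_j\eta_j\rho_j$ on $F_j$. Its composition with $\psi'$ is a standard embedding.
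\end{proof}

\begin{proposition}\label{prop:spheres}
Suppose a closed mesh $Z$ has a tree decomposition into meshes $X_u$, in which adjacent parts meet in a $2$-sphere that is a boundary component of both. Given charts of all the $\wh X_u$, the mesh $Z$ can be charted efficiently.
\end{proposition}

\begin{proof}
If there is only one part, there is nothing to prove. Otherwise choose one chart for each gluing sphere, and pick one gluing sphere $F$. It splits $Z$ into two sides. On each side, root the tree at the part that contains $F$. Apply Lemma~\ref{lem:holes} to each $X_u$, taking as $F_0$ the sphere shared with its parent, or $F$ for the root. The resulting standard embeddings satisfy the hypotheses of Lemma~\ref{lem:nest}. So both sides are charted balls, and Lemma~\ref{lem:basic}(3) applies.
\end{proof}

\section{The Sweep Argument}

In this section we prove the main tool. Homology has coefficients in $\Ztwo$.

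We need one observation about complexes $K$ of convex cells on which a function $h$ is affine. Suppose that no vertex has its value in $[a,b]$. Then for each cell $\sigma$, the polytope $\sigma\cap h^{-1}[a,b]$ has the same face poset as $(\sigma\cap h^{-1}(a))\times[0,1]$, compatibly with inclusions of cells. Matching barycentric subdivisions gives an efficient homeomorphism
\begin{equation}\label{eq:product}
\bigl(K\cap h^{-1}(a)\bigr)\times[0,1]\longrightarrow K\cap h^{-1}[a,b].
\end{equation}
It takes the two ends to the levels $a$ and $b$, and it respects the subcomplexes of $K$.

\medskip
\noindent\textbf{Theorem \ref{thm:sweep}.} \textit{Let $M$ be a mesh with $H_1(M;\Ztwo)=0$ whose boundary is a non-empty union of $2$-spheres. Given a planar order of its vertices and charts of its boundary components, a standard embedding of $M$ can be constructed efficiently.}

\begin{proof}
By Lemma~\ref{lem:holes} it is enough to chart $\wh M$.

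The levels $h=i\pm\frac14$ cut $M$ into \emph{slabs} $h^{-1}[i-\frac14,i+\frac14]$ and $h^{-1}[i+\frac14,i+\frac34]$. From now on we consider only slices at these levels. A \emph{block} is a component of a slab. A \emph{wall} is a component of the intersection of a slab with $\partial M$.

Let $x_i$ be the barycentric coordinate of $v_i$. Cut the tetrahedra along the levels above and along all the sets $\{x_i=\frac12\}$, and subdivide barycentrically. This gives a refinement of polynomial size in which the subsets of $M$ used below are subcomplexes. The word \emph{vertex} will still refer to the $v_i$.

For the slab that contains $v_i$, put $M^\circ=\{x_i\leq\frac12\}$. For a slab without a vertex, put $M^\circ=M$. In both cases $M^\circ$ is a $3$-manifold, divided into convex cells by the original simplices. The corners of these cells are vertices of $M$, or midpoints of edges at $v_i$, and none lies in the slab. So \eqref{eq:product} applies to $M^\circ$ in that slab.

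\smallskip
\emph{Step 1: filling the boundary.}
To each boundary circle of each slice attach an abstract cone, called its \emph{cap}. A wall $A$ is a connected subsurface of a sphere, so $A$ together with the caps of its boundary circles is a $2$-sphere. Let $Q_A$ be the abstract cone over this sphere. It is charted by Lemma~\ref{lem:basic}(4). Put
\[
Z=M\cup\bigcup_A Q_A .
\]
Every circle separates the boundary sphere $F_j$ on which it lies, so the walls in $F_j$ are adjacent in the pattern of a tree. Two balls $Q_A$ meet in a cap if their walls are adjacent, and are disjoint otherwise. By Proposition~\ref{prop:discs}, the union of the $Q_A$ with $A\subset F_j$ is a charted ball. Its boundary is $F_j$. Lemma~\ref{lem:basic}(2) therefore gives a homeomorphism $\wh M\to Z$, and it remains to chart $Z$. Attaching balls along spheres does not change $H_1$, so $H_1(Z)=0$.

\smallskip
\emph{Step 2: cutting along spheres.}
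The order is planar, so each slice together with its caps is a $2$-sphere. These spheres are disjoint. They cut $Z$ into the meshes
\[
X_W=W\cup\bigcup_{A\subset W}Q_A,
\]
one for each block $W$. Since $H_1(Z)=0$, each of the spheres separates $Z$. Hence the $X_W$ form a tree decomposition, and the Mayer--Vietoris sequence gives $H_1(X_W)=0$. By Proposition~\ref{prop:spheres} it suffices to chart each $\wh X_W$. Fix $W$ and write $X=X_W$.

We will twice use the following remark. Suppose that a wall $A$ is identified with $\gamma\times[0,1]$ by \eqref{eq:product}, for a circle $\gamma$. Coning at both ends and applying Lemma~\ref{lem:basic}(2),(4) extends this to an identification
\begin{equation}\label{eq:cap}
Q_A\cong(\text{cap of }\gamma)\times[0,1].
\end{equation}

\smallskip
\emph{Step 3: a block without a vertex.}
Such a block lies in $M^\circ$. By \eqref{eq:product} and \eqref{eq:cap}, $X$ is the product of a $2$-sphere with an interval. So $\wh X$ is the union of a cone over that sphere and a second such cone with a collar attached. Both are charted, by Lemma~\ref{lem:basic}(4) and Lemma~\ref{lem:collar}. Lemma~\ref{lem:basic}(3) then charts $\wh X$.

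\smallskip
\emph{Step 4: a block with a vertex $v=v_i$.}
Let $C=W\cap\{x_i\geq\frac12\}$ and $R=W\cap M^\circ$. Each segment from $v$ to a point of its link meets $C$ in a non-trivial initial segment. So $C$ is a cone with apex $v$, over a polyhedral surface homeomorphic to the link of $v$. It is charted by Lemma~\ref{lem:basic}(4).

If $v$ is an interior vertex, then $C$ misses $\partial M$, and we put $B=C$. If $v\in\partial M$, then $C\cap\partial M$ is a disc contained in a single wall $A_0$, and we put $B=C\cup Q_{A_0}$. In both cases $B$ is a charted ball, by Proposition~\ref{prop:discs}.

By \eqref{eq:product} we have $R\cong L\times[0,1]$, where $L$ is a compact surface, possibly empty or disconnected. The annuli of $\partial L\times[0,1]$ correspond to
\[
R\cap\partial M^\circ=(R\cap C)\cup(R\cap\partial M).
\]
Every wall of $W$ other than $A_0$ is disjoint from $C$, and so it is one of these annuli. The remaining annuli make up $R\cap B$. Cap the circles of $\partial L$ that correspond to walls of the first kind, and let $G_1,\dots,G_r$ be the components of the resulting surface. By \eqref{eq:cap},
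\[
X=B\cup P_1\cup\dots\cup P_r,\qquad P_l\cong G_l\times[0,1],\qquad P_l\cap B\cong\partial G_l\times[0,1],
\]
where the $P_l$ are disjoint.

We claim that each $G_l$ is a disc. The surface $G_l\times\{0\}$ lies in $\partial X$, so it is a subsurface of a sphere. Its boundary is not empty, because $X$ is connected. Put $P=\bigcup_l P_l$. Since $H_1(X)=0$, the Mayer--Vietoris map
\[
H_0(B\cap P)\longrightarrow H_0(B)\oplus H_0(P)
\]
is injective. Two different annuli in the same $P_l$ would give a non-zero element of its kernel. So $G_l$ has exactly one boundary circle, which proves the claim. Each $P_l$ is now charted by Lemma~\ref{lem:basic}(4).

The $r$ disjoint annuli $P_l\cap B$ cut the sphere $\partial B$ into $r+1$ regions. Regions and annuli are adjacent in the pattern of a tree. Each component of $\partial X$ consists of one region, together with one end disc of each $P_l$ whose annulus borders that region. Consequently the balls $P_l$ and the cones over the components of $\partial X$ form a tree decomposition as in Proposition~\ref{prop:discs}. Their union $B'$ is thus a charted ball. We have $\wh X=B\cup B'$ and $B\cap B'=\partial B=\partial B'$, so Lemma~\ref{lem:basic}(3) charts $\wh X$.

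\smallskip
There are polynomially many blocks, and they are treated independently. Each step has a bounded number of rounds. Hence the whole construction is efficient.
\end{proof}

\section{Construction of Bijective Mappings}

The position of a mesh in space enters only through the following lemma.

\begin{lemma}\label{lem:space}
Let $M$ be a mesh in $\Real^3$ whose boundary components are $2$-spheres. Then $H_1(M;\Ztwo)=0$, and the lexicographic order of its vertices is planar.
\end{lemma}

\begin{proof}
Let $M^*$ be the closure of the complement of $M$ in $S^3$. In the exact sequence $H_1(\partial M)\to H_1(M)\oplus H_1(M^*)\to H_1(S^3)$ the outer groups vanish, so $H_1(M)=0$.

The lexicographic order is induced by the linear function $x+\varepsilon y+\varepsilon^2z$ for small $\varepsilon>0$. The cell structure of a level set through no vertex depends only on which vertices lie below it. So every slice is homeomorphic to a component of a plane section of $M$.
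\end{proof}

\noindent\textbf{Theorem \ref{thm:map}.} \textit{There is an absolute constant $c$ with the following property. Let $M$ and $N$ be meshes in $\Real^3$, each homeomorphic to a ball and with at most $n$ tetrahedra. Let $\varphi:\partial M\to\partial N$ be a PL homeomorphism with at most $n$ pieces. Then $M$ and $N$ have refinements with $O(n^c)$ tetrahedra and a simplicial isomorphism $\Phi$ between these refinements that extends $\varphi$. They can be computed in polynomial time.}

\begin{proof}
Chart $\partial M$ and $\partial N$ by Lemma~\ref{lem:basic}(3). Lemma~\ref{lem:space} and Theorem~\ref{thm:sweep} give charts of $M$ and $N$. By Lemma~\ref{lem:basic}(2), $\varphi$ extends to a PL homeomorphism $\Phi:M\to N$ with $s=n^{O(1)}$ pieces.

It remains to make $\Phi$ simplicial. The images of the three-dimensional pieces cover $N$. Take the $O(s)$ planes spanned by their faces. The cells of this arrangement that lie in $N$ form a complex of convex cells, and each cell lies in the image of a single piece. Triangulate this complex by pulling its vertices in a fixed order \cite{DRS}. We obtain a refinement of $N$ with $O(s^3)$ tetrahedra. The map $\Phi^{-1}$ takes each of them affinely into a tetrahedron of $M$. Their images form the required refinement of $M$.
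\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shell}]
Carry out the proof above with $N=\Delta$, and with a chart of $\partial M$ as $\varphi$. The subdivision of $\Delta$ by planes $\ell_i=0$ is regular, since its cells are the domains of linearity of $\sum_i|\ell_i|$. Pulling preserves regularity, and regular triangulations are shellable \cite{DRS,Ziegler}.
\end{proof}

\noindent\textbf{Theorem \ref{thm:schoenflies}.} \textit{Let $\Sigma$ be a polyhedral $2$-sphere with $n$ triangles in the interior of a tetrahedron $T\subset\Real^3$. One can compute in polynomial time a PL homeomorphism of $T$ with $n^{O(1)}$ pieces that fixes $\partial T$ pointwise and maps $\Sigma$ onto the boundary of a tetrahedron. It is joined to the identity by a PL isotopy, fixed on $\partial T$, with $n^{O(1)}$ pieces.}

\begin{proof}
Cut $T$ by the planes of the triangles of $\Sigma$, and triangulate. This gives a mesh with $O(n^3)$ tetrahedra. The sphere $\Sigma$ separates it into an inner mesh $U$ and an outer mesh $V$. Choose a chart $\rho$ of $\Sigma$ and an affine bijection $\theta:T\to\Delta$.

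By Lemma~\ref{lem:space} and Theorem~\ref{thm:sweep}, $V$ has a standard embedding that equals $\theta$ on $\partial T$ and $\alpha_1\rho$ on $\Sigma$. Likewise $U$ has a chart that equals $\rho$ on $\Sigma$. Lemma~\ref{lem:nest} combines them into a homeomorphism $T\to\Delta$ that takes $\Sigma$ onto $\alpha_1(\partial\Delta)$. Composing with $\theta^{-1}$ gives the required map $\Phi$.

For the isotopy, consider the homeomorphism of $\partial(T\times[0,1])$ that equals $\Phi$ on $T\times\{1\}$ and is the identity elsewhere. Cone it from an interior point of $T\times[0,1]$. The result preserves the last coordinate, and its number of pieces is proportional to that of $\Phi$.
\end{proof}

\section{An Exponential Example}

The example uses a braid followed by its inverse, as in \cite{HST}. We need one known fact \cite[Chapter 14]{FM}. If $b$ is a pseudo-Anosov mapping class of a surface and $\gamma$ is an essential, non-peripheral simple closed curve, then the geometric intersection number of $b^{-k}(\gamma)$ and $\gamma$ is $\Omega(\lambda^k)$ for some $\lambda>1$.

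\medskip
\noindent\textbf{Theorem \ref{thm:lower}.} \textit{There is $\lambda>1$ such that for every $k$ there are meshes $M_k,N_k$ in $\Real^3$ with $O(k)$ tetrahedra, both handlebodies of genus three, and a PL homeomorphism $\partial M_k\to\partial N_k$ with $O(k)$ pieces, with the following property. The boundary map extends to a PL homeomorphism $M_k\to N_k$, but every such extension has $\Omega(\lambda^k)$ pieces.}

\begin{proof}
Let $J$ be a square, and let $S$ be $J$ with three open square holes removed. Fix a PL homeomorphism $b$ of $J$ that is the identity on $\partial J$ and on the holes, and whose class on $S$ is pseudo-Anosov. One may take a representative of the pure braid $(\sigma_1\sigma_2^{-1})^3$. Fix a polygon $\gamma\subset S$ as above. By Lemma~\ref{lem:basic}(2) there is a PL homeomorphism $H$ of $J\times[0,1]$ that equals $b$ on the top face and is the identity on the other faces.

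Let $M_k=S\times[0,2k]$. Define an embedding $G:M_k\to\Real^3$ on the lower half by
\[
G(x,j+t)=H(b^j(x),t)+(0,j),\qquad j=0,\dots,k-1,\quad t\in[0,1].
\]
Extend it to the upper half so that it commutes with the reflection in the plane $z=k$. The image $N_k$ is a stack of $2k$ translates and mirror images of the fixed polyhedron $H(S\times[0,1])$. So both $M_k$ and $N_k$ have meshes with $O(k)$ tetrahedra. The restriction of $G$ to $\partial M_k$ has $O(k)$ pieces, because $G$ is the identity on the top and bottom, and $b$ is the identity on $\partial S$. This restriction is our boundary map, and $G$ extends it.

Let $\Phi$ be any extension, with $s$ pieces. The map $G^{-1}\Phi$ fixes $S\times\{0\}$, so it induces the identity on $\pi_1(M_k)$. Hence the loop $\Phi^{-1}(\gamma\times\{k\})$ is freely homotopic to
\[
G^{-1}(\gamma\times\{k\})=b^{-k}(\gamma)\times\{k\}.
\]
The former loop consists of $O(s)$ segments. After a small perturbation, its projection to $S$ crosses $\gamma$ only $O(s)$ times. This projection is freely homotopic to $b^{-k}(\gamma)$, so $s=\Omega(\lambda^k)$.
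\end{proof}

\section{Conclusions}

We have shown that a prescribed boundary bijection between two meshes of ball topology in $\Real^3$ extends to a simplicial bijection after polynomial refinement, and that the extension can be found in polynomial time. The same construction straightens polyhedral spheres in space.

The result settles the complexity of the problem, but it is not yet a practical algorithm. The exponent that comes out of the proof is large, and we have not computed it. The construction also refines the boundary triangles, and it controls distortion only through the bit length of the coordinates.

It would be interesting to find the optimal exponent, which is $2$ in the plane. Theorem~\ref{thm:lower} does not address genus one and two.

\section{Appendix}

Here we prove the two lemmas on collars and on turning a sphere inside out.

\medskip
\noindent\textbf{Lemma \ref{lem:collar}.} \textit{Let $Y$ be a mesh, and let $Y^+$ be obtained by attaching $\partial Y\times[0,1]$ along $\partial Y\times\{0\}$. A PL homeomorphism $Y^+\to Y$ that sends $(y,1)$ to $y$ for all $y\in\partial Y$ can be constructed efficiently.}

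\begin{proof}
Replace $Y$ by its barycentric subdivision, and colour each vertex by the dimension of the face it came from. Adjacent vertices have different colours. Each boundary triangle $abc$ has the colours $0,1,2$, in this order. Write $v'=(v,1)$, and triangulate $abc\times[0,1]$ by the tetrahedra
\[
a'abc,\qquad a'b'bc,\qquad a'b'c'c.
\]
These triangulations fit together. Let $Y_l$ be $Y$ together with the first $l$ tetrahedra of every prism, so that $Y_0=Y$ and $Y_3=Y^+$.

The mesh $Y_{l+1}$ arises from $Y_l$ as follows. For every vertex $v\in\partial Y$ of colour $l$, attach the cone with apex $v'$ over the star of $v$ in $\partial Y_l$. Let $K$ be the link of $v$ in $Y_l$, which is a disc. The star of $v$ in $Y_l$ is the cone over $K$. Its star in $Y_{l+1}$ is the cone over the sphere $K\cup(v'*\partial K)$. Both stars are charted by Lemma~\ref{lem:basic}(4). The simplicial map that fixes $K$ and sends $v'$ to $v$ is a homeomorphism between their boundaries. Extend it by Lemma~\ref{lem:basic}(2).

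No two vertices of colour $l$ are adjacent. So each of these stars meets the other stars, and the remaining tetrahedra, only within its disc $K$. Extending by the identity gives a homeomorphism $Y_{l+1}\to Y_l$. On the boundary it is simplicial and replaces each $v'$ of colour $l$ by $v$. The composition of the three maps is the required homeomorphism.
\end{proof}

\noindent\textbf{Lemma \ref{lem:invert}.} \textit{Let $\sigma$ be a tetrahedron in the interior of a facet of $\Delta^4$. A PL homeomorphism $\iota:\partial\Delta^4\setminus\inter\sigma\to\sigma$ that fixes $\partial\sigma$ pointwise can be constructed efficiently.}

\begin{proof}
Identify the facet with a tetrahedron $T\subset\Real^3$, and let
\[
\Pi=\conv\bigl(T\times\{0\}\,\cup\,\sigma\times\{1\}\bigr)\subset\Real^4 .
\]
This polytope has eight vertices. Since $\sigma\subset\inter T$, it is the region between $T\times\{0\}$ and the graph of a concave PL function on $T$ that vanishes exactly on $\partial T$. Map $T$ vertically onto this graph. Map the other four facets of $\Delta^4$ onto $T\times\{0\}$ by sending the fifth vertex to its barycenter. This gives a PL homeomorphism $\partial\Delta^4\to\partial\Pi$ that translates $\sigma$ onto the top facet $\sigma\times\{1\}$.

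Triangulate $\partial\Pi$ without new vertices. Project centrally onto the top facet from a point just above its barycenter, for which polynomially many bits suffice. This is the Schlegel projection \cite[Lecture 5]{Ziegler}. It carries the other tetrahedra of $\partial\Pi$ to an isomorphic triangulation of the top facet, and it fixes the four vertices of that facet. The simplicial map with the same values on vertices is therefore a homeomorphism from $\partial\Pi$, with the interior of the top facet removed, onto the top facet. It fixes the boundary of the top facet pointwise. Composing the two maps and translating back gives $\iota$, with a bounded number of pieces.
\end{proof}

\end{document}
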